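\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}{Definition}
\numberwithin{equation}{section}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\D}{\mathcal{D}}

\begin{document}
\title{Cohn-Vossen theory for Gauss--Bonnet curvatures of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an a priori $L^{1}$ bound for the Gauss--Bonnet curvatures of order at most three on noncollapsed manifolds of any dimension with sectional curvature bounded below. The third of these curvatures is the first to which nonnegative sectional curvature gives no sign. For complete manifolds with nonnegative sectional curvature and Euclidean volume growth, we deduce the Gauss--Bonnet form of Yau's curvature integral estimate up to order three. In dimension six we show that the total curvature converges absolutely and satisfies the Cohn-Vossen inequality. The proofs rest on a gradient estimate for a Monge--Amp\`ere equation.
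\end{abstract}

\section{Introduction}

The theorem of Cohn-Vossen \cite{CV1935} makes two assertions about a complete noncompact surface with Gaussian curvature $K\ge0$. The total curvature is finite, and
\begin{equation}\label{CV}
\int_{M}K\,d\mu_{g}\le2\pi\chi(M).
\end{equation}
Huber \cite{Hu1957} and Finn \cite{Fi1965} developed this into a theory which relates total curvature to the topology and the geometry at infinity. In higher dimensions even the first assertion is a serious problem.

Throughout the paper manifolds are smooth, connected and without boundary. We write $B_{l}(p)$ for a geodesic ball, $d_{p}$ for the distance from $p$, $V_{g}$ for volume, $Rm$ for the curvature tensor, $R_{g}$ for the scalar curvature, and $K_{\min}(x)$ for the least sectional curvature at $x$. The algebraic curvature tensor of constant curvature one is denoted by $G$. For algebraic curvature tensors, $S\ge S'$ means that $S-S'$ has nonnegative \emph{sectional} curvature. When $Rm\ge0$, the asymptotic volume ratio is
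\[
\nu=\lim_{l\to\infty}\frac{V_{g}(B_{l}(p))}{\omega_{n}l^{n}}\in[0,1].
\]

As a generalization of (\ref{CV}), Yau \cite[Problem 9]{Yau1992} asked whether
\begin{equation}\label{Yau}
l^{2k-n}\int_{B_{l}(p)}\sigma_{k}(Ric)\,d\mu_{g}
\end{equation}
stays bounded as $l\to\infty$ when $Ric\ge0$. The case $k=1$ is now well understood. Petrunin \cite{Pe2009} proved that
\begin{equation}\label{Petrunin}
\int_{B_{1}(p)}R_{g}\,d\mu_{g}\le C(n)\quad\text{on every complete manifold with }Rm\ge-G.
\end{equation}
Ma \cite{Ma2026} computed the limit of (\ref{Yau}) for locally conformally flat manifolds with $Ric\ge0$. For general manifolds with $Ric\ge0$ the bound is false \cite{HZ2026,Xu2026a,Ch2026}, but it holds if $\nu>0$ \cite{Xu2026c,HHL2026}. Under $Rm\ge0$, Xu \cite{Xu2026b} showed that the limit exists and found its sharp bound for $n\le6$.

For $k\ge2$, Yang \cite{Ya2013} showed that (\ref{Yau}) can be unbounded. The natural replacement for $\sigma_{k}(Ric)$ is the $k$th Gauss--Bonnet (or Lipschitz--Killing) curvature $H_{k}$, whose definition is recalled in Section 2. One has
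\[
H_{1}=\tfrac12R_{g},\qquad H_{2}=\tfrac18\left(|Rm|^{2}-4|Ric|^{2}+R_{g}^{2}\right),
\]
and $\int_{M}H_{k}\,d\mu_{g}=(2\pi)^{k}\chi(M)$ on a closed manifold of dimension $2k$. On a locally conformally flat manifold, $H_{k}$ is a constant multiple of $\sigma_{k}$ of the Schouten tensor.

The main difficulty is the sign of $H_{k}$. If $Rm\ge0$, then $H_{2}\ge0$ by a lemma of Milnor \cite{Ch1955,BG1964}. This is the basis of the four-dimensional Cohn-Vossen inequality of Poor \cite{Po1974} and Walter \cite{Wa1975}, and of the sharp estimates in \cite{Xu2026b}. If the curvature operator is nonnegative, then every $H_{k}$ is nonnegative \cite{BK1978}, a fact used in \cite{GLL2026,Xu2026b}. But Geroch \cite{Ge1976} found a six-dimensional curvature tensor with positive sectional curvature and $H_{3}<0$. So from dimension six on, the Gauss--Bonnet formula gives no control of $\int|H_{n/2}|$, and it does not show that an open manifold has a total curvature at all.

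We estimate a nonnegative quantity which dominates $|H_{n/2}|$. Let $S\ge0$ be an algebraic curvature tensor on $T_{x}M$. Its sectional curvature is nonnegative with respect to every inner product $A$ on $T_{x}M$. Define the \emph{affine scalar curvature}
\[
\D(S)=\inf\left\{ \frac{\operatorname{scal}_{A}(S)}{n(n-1)};\ A>0,\ {\det}_{g}A=1\right\} .
\]
For a surface, $\D(Rm)=K$. For a convex hypersurface of $\mathbb{R}^{n+1}$, $\D(Rm)^{n/2}$ is the Gauss--Kronecker curvature. In general $\D(Rm)\ge K_{\min}$ and, if $n$ is even, $|H_{n/2}|\le C(n)\D(Rm)^{n/2}$.

Our approach is to solve, on a nearly round convex domain, a regularization of
\begin{equation}\label{Darboux}
\det\nabla^{2}u=\left(\Lambda^{2}\,\D\,(1-|\nabla u|^{2})_{+}\right)^{n/2}
\end{equation}
with a large constant $\Lambda$, and to insert $\nabla u$ into a Thom form. The equation forces a nonnegative term of the resulting identity to absorb the Gauss--Bonnet integrand. The estimate obtained in this way degenerates where $|\nabla u|$ approaches $1$. We exclude this by showing that each halving of $1-|\nabla u|$ uses up a fixed part of a bounded integral. This leads to the first main result, proved in Section 3.

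\begin{thm}\label{thm1}
Let $(M^{n},g)$, $n\ge3$, be complete with $Rm\ge-G$ and $V_{g}(B_{1}(p))\ge v>0$. Suppose either that $n\le6$, or that the curvature operator is at least $-1$. Then
\[
\int_{B_{1}(p)}\D(Rm+G)^{n/2}\,d\mu_{g}\le C(n,v).
\]
\end{thm}

In Section 4 we pass to all dimensions by slicing with convex hypersurfaces. The second main result extends Petrunin's estimate (\ref{Petrunin}), for noncollapsed manifolds, to quantities which are quadratic and cubic in the curvature.

\begin{thm}\label{thm2}
Let $(M^{n},g)$, $n\ge3$, be complete with $Rm\ge-G$ and $V_{g}(B_{1}(p))\ge v>0$. Then for $k\le3$ and $2k\le n$,
\[
\int_{B_{1}(p)}|H_{k}|\,d\mu_{g}\le C(n,v).
\]
Moreover,
\[
\int_{B_{1}(p)}(1+K_{\min})^{\min\{n,6\}/2}\,d\mu_{g}\le C(n,v).
\]
\end{thm}

For $n\le6$ the last exponent is optimal, as one sees by rounding off the tip of a circular cone. The third main result answers Yau's question up to order three, with $H_{k}$ in place of $\sigma_{k}(Ric)$, for nonnegative sectional curvature and Euclidean volume growth.

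\begin{thm}\label{thm3}
Let $(M^{n},g)$, $n\ge3$, be complete with $Rm\ge0$ and $\nu>0$. Then for $k\le3$, $2k\le n$, and all $p\in M$, $l>0$,
\[
l^{2k-n}\int_{B_{l}(p)}\left(|H_{k}|+K_{\min}^{k}\right)d\mu_{g}\le C(n,\nu).
\]
\end{thm}

The fourth main result gives both assertions of Cohn-Vossen's theorem in the first dimension where the integrand can be negative.

\begin{thm}\label{thm4}
Let $(M^{n},g)$, $n\ge3$, be complete with $Rm\ge0$ and $\nu>0$. If $n\le6$, or if the curvature operator is nonnegative, then
\[
\int_{M}K_{\min}^{n/2}\,d\mu_{g}\le\int_{M}\D(Rm)^{n/2}\,d\mu_{g}\le C(n,\nu).
\]
If $n=6$, the total curvature converges absolutely, and
\[
\int_{M}|H_{3}|\,d\mu_{g}\le C(\nu),\qquad\int_{M}H_{3}\,d\mu_{g}\le(2\pi)^{3}\chi(M).
\]
\end{thm}

Several ingredients come from earlier work. Equation (\ref{Darboux}) is modeled on the Darboux equation for the height function in Weyl's embedding problem. Testing a divergence-free positive tensor against the solution of a Monge--Amp\`ere equation is the idea behind Serre's compensated integrability \cite{Se2018}. The contact argument in Section 3 is the Alexandrov--Bakelman--Pucci method in the form given by Cabr\'e \cite{Ca1997}; see also \cite{Br2023}. Our strictly convex functions follow Perelman \cite{Pe1994} and Kapovitch \cite{Ka2002}. Induction on dimension through level sets goes back to \cite{Pe2009}; see also \cite{LP2024}. Once absolute convergence is known, the last inequality of Theorem \ref{thm4} follows from a convex exhaustion as in \cite{Po1974,Wa1975}.

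The results have two limitations. First, we do not bound $|H_{k}|$ for $k\ge4$ under a sectional curvature bound alone. For $n\ge7$ our identity contains terms without a sign which involve $\nabla^{2}u$ itself, and (\ref{Darboux}) does not control them. Second, unlike the constant in (\ref{Petrunin}), our constants depend on the volume. We do not know whether this dependence is necessary.

\section{An integral estimate for convex functions}

In this section we show that a Monge--Amp\`ere inequality for a convex function implies an integral estimate with a constant depending only on the dimension.

\subsection{Gauss--Bonnet curvatures and affine scalar curvature}

Let $S$ be an algebraic curvature tensor on an $n$-dimensional Euclidean space, with the convention that $S_{1212}$ is a sectional curvature. For a subspace $P$ with orthonormal basis $e_{1},\dots,e_{2k}$, put
\[
\Pf(S|_{P})=\frac{1}{4^{k}k!}\sum_{\sigma,\pi\in\mathfrak{S}_{2k}}\operatorname{sgn}\sigma\operatorname{sgn}\pi\prod_{j=1}^{k}S_{\sigma(2j-1)\sigma(2j)\pi(2j-1)\pi(2j)}.
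\]
In the algebra of double forms this is the value of $S^{k}/k!$ on $P$, and $G=g^{2}/2$. Given an orthonormal basis of the whole space, let $S_{I}$ be the restriction of $S$ to the span of $\{e_{i};i\in I\}$, with $\Pf(S_{\emptyset})=1$. The binomial formula gives, for $|J|=2k$,
\begin{equation}\label{binomial}
\Pf((S+tG)_{J})=\sum_{j=0}^{k}(2j-1)!!\,t^{j}\sum_{I\subset J,\ |I|=2k-2j}\Pf(S_{I}).
\end{equation}

\begin{Def}
For a symmetric form $A$ with eigenvalues $\lambda_{i}$ and orthonormal eigenvectors $e_{i}$, set
\[
N_{k}(S,A)=*\frac{S^{k}A^{n-2k}}{k!\,(n-2k)!}=\sum_{|I|=2k}\Pf(S_{I})\prod_{l\notin I}\lambda_{l}.
\]
We put $H_{k}(S)=N_{k}(S,g)$ and $H_{k}=H_{k}(Rm)$.
\end{Def}

Thus $N_{0}=\det A$. If $n$ is even, $N_{n/2}=\Pf(S)$ does not involve $A$. If $A>0$, then $2N_{1}(S,A)=\operatorname{scal}_{A}(S)\det A$.

\begin{lem}\label{algebra}
Let $S\ge0$.
\begin{itemize}
\item[(i)] For every $A>0$, $N_{1}(S,A)\ge\D(S)(\det A)^{1-2/n}$.
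\item[(ii)] $\D$ is monotone, and $\D(S)$ is at least the least sectional curvature of $S$. It is continuous on the tensors of positive sectional curvature.
\item[(iii)] If $n$ is even, $|\Pf(S)|\le C(n)\D(S)^{n/2}$.
\end{itemize}
\end{lem}

\begin{proof}
Item (i) follows from the definition and homogeneity in $A$. For (ii), $\D$ is an infimum of monotone linear functions. So it is monotone and concave, hence continuous in the interior of its domain. Also $\D(G)=1$ by the inequality of arithmetic and geometric means.

For (iii), let $\det A=1$. Each sectional curvature of $S$ with respect to $A$ lies between $0$ and $\operatorname{scal}_{A}(S)$. By polarization, the components of $S$ in an $A$-orthonormal basis are bounded by $C(n)\operatorname{scal}_{A}(S)$. The expression defining $\Pf(S)$ is unchanged by a change of basis of determinant $\pm1$. Hence $|\Pf(S)|\le C(n)\operatorname{scal}_{A}(S)^{n/2}$, and we take the infimum over $A$.
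\end{proof}

\begin{Def}
For $n\ge3$, a tensor $S$ satisfies condition (P) if $\Pf(S|_{P})\ge0$ for every subspace $P$ of even dimension less than $n$.
\end{Def}

Condition (P) implies $S\ge0$. Milnor's lemma \cite{Ch1955,BG1964} states that $\Pf(S)\ge0$ for every four-dimensional $S\ge0$. Hence for $n\le6$, (P) is equivalent to $S\ge0$. In any dimension (P) holds if the curvature operator of $S$ is nonnegative. Indeed, $S$ is then a sum of terms $\omega\otimes\omega$ with $\omega$ a $2$-form, so $S^{k}$ is a sum of terms $\alpha\otimes\alpha$.

\subsection{The Thom form identity}

By a \emph{domain} we mean a compact connected $n$-dimensional submanifold with nonempty smooth boundary.

\begin{lem}\label{Thom}
Let $\phi_{0},\dots,\phi_{[n/2]}$ be smooth functions on $[0,\infty)$ which vanish on $[1,\infty)$ and satisfy $\phi_{k}=-2\phi_{k+1}'$. Let $u$ be smooth on a domain $\Omega$, with $\nabla^{2}u>0$. Suppose that on $\partial\Omega$ the function $u$ is constant and $|\nabla u|\ge1$. Then
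\[
\sum_{k}\int_{\Omega}\phi_{k}(|\nabla u|^{2})\,N_{k}(Rm,\nabla^{2}u)\,d\mu_{g}=\int_{\mathbb{R}^{n}}\phi_{0}(|y|^{2})\,dy.
\]
\end{lem}

\begin{proof}
The gradient of $u$ points outward on $\partial\Omega$, and all its zeros are nondegenerate minima of $u$. Since $\Omega$ is connected, there is exactly one zero and $\Omega$ is a ball.

We use the Thom form of Mathai and Quillen \cite{MQ1986}, \cite[Section 1.6]{BGV1992}. Up to a constant factor it is a closed $n$-form $e^{-|y|^{2}/2}\sum_{k}U_{k}$ on the total space of the tangent bundle. Here $U_{k}$ is homogeneous of degree $n-2k$ under dilation of the fibers, and its pullback by $\nabla u$ is $N_{k}(Rm,\nabla^{2}u)\,d\mu_{g}$. By dilation, $\sum_{k}t^{-k}e^{-t|y|^{2}/2}U_{k}$ is closed for every $t>0$.

In view of the recursion, closedness of $U=\sum_{k}\phi_{k}(|y|^{2})U_{k}$ at a point is a linear condition on the values of $(\phi_{0}',\phi_{0},\dots,\phi_{[n/2]})$ there. For the exponential families these values are proportional to $(-t/2,1,t^{-1},\dots,t^{-[n/2]})$, and such vectors span the whole space. Hence $U$ is closed.

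By Stokes' theorem, $\int_{\Omega}(s\nabla u)^{*}U$ is independent of $s\ge1$. As $s\to\infty$ the integrand concentrates at the zero of $\nabla u$. The term $k=0$ tends to $\int_{\mathbb{R}^{n}}\phi_{0}(|y|^{2})dy$, and the other terms are $O(s^{-2k})$.
\end{proof}

\subsection{Absorption of the Gauss--Bonnet integrand}

\begin{prop}\label{absorb}
For $n\ge3$ there are $\Lambda\ge1$, $c_{0}\in(0,1)$ and $C_{0}$, depending only on $n$, with the following property. Let $\kappa\ge0$, and let $W=Rm+\kappa G$ satisfy (P) on a domain $\Omega$. Let $u\in C^{\infty}(\Omega)$ vanish on $\partial\Omega$, and put $\tau=1-|\nabla u|^{2}$. Suppose that for some $\mu>0$,
\begin{equation}\label{subsol}
\nabla^{2}u\ge\mu g,\qquad\kappa\le c_{0}\mu^{2},\qquad\det\nabla^{2}u\ge\left(\Lambda^{2}\tau_{+}\D(W)\right)^{n/2}.
\end{equation}
Then
\[
\int_{\{\tau>0\}}\left(\det\nabla^{2}u+N_{1}(W,\nabla^{2}u)\right)d\mu_{g}\le C_{0}.
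\]
\end{prop}

\begin{proof}
Suppose first that $|\nabla u|\ge1$ on $\partial\Omega$. Let $\chi:\mathbb{R}\to[0,1]$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$. As functions of $\tau\le1$, define
\begin{equation}\label{weights}
\phi_{1}=e^{\tau}\chi(\tau),\qquad\phi_{0}=2\frac{d\phi_{1}}{d\tau},\qquad\phi_{k+1}(\tau)=\frac12\int_{0}^{\tau}\phi_{k}\quad(k\ge1).
\end{equation}
As functions of $1-\tau$ they satisfy the hypotheses of Lemma \ref{Thom}. They are nonnegative, $\phi_{1}\le\phi_{0}$, and $\phi_{k+1}\le\tau\phi_{k}\le\phi_{k}$ for $k\ge1$. The right side of the identity in Lemma \ref{Thom} is at most $e|\mathbb{S}^{n-1}|$.

Write $A=\nabla^{2}u$ and $N_{k}=N_{k}(W,A)$. By (P), $N_{k}\ge0$ for $2k<n$. By (\ref{binomial}), in an eigenbasis of $A$,
\[
N_{k}(Rm,A)=\sum_{j=0}^{k}(2j-1)!!\,(-\kappa)^{j}\sum_{|I|=2k-2j}\Pf(W_{I})\,\sigma_{n-2k}(\lambda_{l};l\notin I).
\]
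For $j\ge1$ we have $\Pf(W_{I})\ge0$ and $\sigma_{n-2k}(\lambda_{l};l\notin I)\le2^{n}\mu^{-2j}\prod_{l\notin I}\lambda_{l}$. Therefore
\[
\phi_{k}\left|N_{k}(Rm,A)-N_{k}\right|\le C(n)c_{0}\sum_{i<k}\phi_{i}N_{i}.
\]
We fix $c_{0}$ so that the sum of these errors is at most $\frac14\sum_{2i<n}\phi_{i}N_{i}$.

If $n$ is even, there remains the term $N_{n/2}=\Pf(W)$, which has no sign. Where $\tau>0$, Lemma \ref{algebra}(i) and (\ref{subsol}) give
\begin{equation}\label{N1lower}
N_{1}\ge\Lambda^{n-2}\tau^{n/2-1}\D(W)^{n/2};
\end{equation}
this holds for odd $n$ as well. So by Lemma \ref{algebra}(iii),
\[
\phi_{n/2}|N_{n/2}|\le C(n)\tau^{n/2-1}\phi_{1}\D(W)^{n/2}\le C(n)\Lambda^{2-n}\phi_{1}N_{1}.
\]
We fix $\Lambda$ so that $C(n)\Lambda^{2-n}\le\frac14$. Lemma \ref{Thom} now yields
\begin{equation}\label{chi}
\int_{\Omega}\chi(\tau)(N_{0}+N_{1})\,d\mu_{g}\le2e|\mathbb{S}^{n-1}|=:C_{0}.
\end{equation}

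In general $u\le0$, and $\nabla u\ne0$ on $\partial\Omega$ by strict convexity. Given $\delta>0$, choose a smooth convex $F$ with $F(s)=s$ for $s\le-\delta$ and with $F'(0)$ so large that $|\nabla F(u)|\ge1$ on $\partial\Omega$. Since $F'\ge1$, we have $\nabla^{2}F(u)\ge\nabla^{2}u$ and $|\nabla F(u)|\ge|\nabla u|$. Thus $F(u)-F(0)$ also satisfies (\ref{subsol}). Applying (\ref{chi}) to it bounds the integral for $u$ over $\{u<-\delta\}$. Finally let $\delta\to0$ and let $\chi$ increase to the characteristic function of $(0,\infty)$.
\end{proof}

\section{Affine scalar curvature estimate}

Let $\mathcal{M}(n,v)$ be the class of pointed complete $n$-manifolds $(M,g,p)$ with $Rm\ge-G$ and $V_{g}(B_{1}(p))\ge v$. By the Bishop--Gromov comparison for spheres and balls, there are $r_{0}\in(0,1)$ and $\nu_{0}>0$, depending only on $n$ and $v$, such that for $0<s<s'\le r_{0}$ and $x\in B_{1}(p)$,
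\begin{equation}\label{volume}
V_{g}(B_{s'}(p)\setminus B_{s}(p))\ge\nu_{0}(s'^{n}-s^{n}),\qquad V_{g}(B_{s}(x))\ge\nu_{0}s^{n}.
\end{equation}
The phrase \emph{at scale $r$} means that we use the metric $r^{-2}g$ and call it $g$ again. Its sectional curvature is at least $-r^{2}$, and (\ref{volume}) holds for radii up to $r_{0}/r$. In this section $c$ and $C$ without arguments depend only on $n$.

\subsection{Nearly round convex domains}

\begin{lem}\label{directions}
There are $\theta>0$, $N$ and $L_{0}\ge32$, depending only on $n$ and $v$, with the following property. Let $(M,g,p)\in\mathcal{M}(n,v)$, $L\ge L_{0}$ and $2Lr\le r_{0}$. At scale $r$ there are points $q_{1},\dots,q_{N}$ with $L\le d(p,q_{i})\le2L$ such that
\[
\max_{i}|Q(\xi_{i})|\ge\theta\max_{|\xi|=1}|Q(\xi)|
\]
whenever $x\in B_{4}(p)$, $\xi_{i}$ is the initial direction of a minimizing geodesic from $x$ to $q_{i}$, and $Q$ is a polynomial of degree at most two on $T_{x}M$.
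\end{lem}

\begin{proof}
Let $\theta\in(0,1)$ and $L\ge32/\theta$. By (\ref{volume}), a maximal $\theta L$-separated subset of $B_{2L}(p)\setminus B_{L}(p)$ has at least $c\nu_{0}\theta^{-n}$ points. We can therefore choose $N=\lceil c\nu_{0}\theta^{1-n}\rceil$ of them whose distances from $p$ differ by at most $\theta L/4$. Their distances from $x$ differ by at most $\theta L/2$. For $i\ne j$, Toponogov's theorem gives
\[
\theta L\le d(q_{i},q_{j})\le\theta L/2+CL\,\angle(\xi_{i},\xi_{j}).
\]
So the $\xi_{i}$ are $c\theta$-separated.

Normalize $\max_{|\xi|=1}|Q|=1$. Then $Q$ is $C$-Lipschitz on $\mathbb{S}^{n-1}$. If $|Q(\xi_{i})|<\theta$ for all $i$, the set $\{|Q|\le C\theta\}\subset\mathbb{S}^{n-1}$ has measure at least $cN\theta^{n-1}\ge c\nu_{0}$. But the restrictions of the normalized polynomials to the sphere form a compact family, and each vanishes only on a null set. So this measure tends to zero uniformly as $\theta\to0$. It suffices to fix $\theta$ small.
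\end{proof}

Let $\alpha_{p}(s)$ be the measure of the set of unit vectors at $p$ whose geodesics minimize on $[0,s]$. The function $\alpha_{p}$ is nonincreasing and takes values in $[0,|\mathbb{S}^{n-1}|]$.

\begin{lem}\label{round}
For $\eta\in(0,\frac{1}{100})$ there are $L\ge L_{0}$ and $\zeta>0$, depending only on $n,v,\eta$, with the following property. Let $(M,g,p)\in\mathcal{M}(n,v)$, and suppose that
\begin{equation}\label{good}
2Lr\le r_{0},\qquad\alpha_{p}(\eta r/10)-\alpha_{p}(Lr)<\zeta.
\end{equation}
Then at scale $r$ there is a smooth function $\Phi$ on $B_{3}(p)$ with
\[
|\Phi-d_{p}|\le\eta,\qquad|\nabla\Phi|\le2,\qquad\nabla^{2}\Phi\ge L^{-1}g.
\]
\end{lem}

\begin{proof}
Work at scale $r$, and put $\eta'=\eta/10$. Let $Z$ be the union of the minimizing geodesics of length $L$ from $p$. In polar coordinates, (\ref{good}) shows that $B_{5}(p)\setminus(B_{\eta'}(p)\cup Z)$ has volume at most $C\zeta$. Choose $\zeta$ with $C\zeta<\nu_{0}\eta'^{n}$. By (\ref{volume}), every point of $B_{4}(p)$ is then within $2\eta'$ of $Z$. The function
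\[
b=\max\{L-d_{q};\ d(p,q)=L\}
\]
is $1$-Lipschitz, and $b\le d_{p}$ with equality on $Z$. Hence $|b-d_{p}|\le4\eta'$ on $B_{4}(p)$.

Hessian comparison gives, in the barrier sense,
\begin{equation}\label{hess}
\nabla^{2}d_{q}\le2L^{-1}g\quad\text{on }B_{4}(p),\quad\text{if }d(p,q)\ge L.
\end{equation}
So $\nabla^{2}b\ge-2L^{-1}g$. With the points of Lemma \ref{directions}, let
\[
\Psi=\sum_{i=1}^{N}\left(5+d(p,q_{i})-d_{q_{i}}\right)^{2}.
\]
Each bracket lies in $[1,9]$ on $B_{4}(p)$. So $0\le\Psi\le81N$, and $\Psi$ is $18N$-Lipschitz. By (\ref{hess}) and Lemma \ref{directions} for linear $Q$, we have in the barrier sense
\[
\nabla^{2}\Psi\ge2\sum_{i}\xi_{i}\otimes\xi_{i}-36NL^{-1}g\ge\theta^{2}g
\]
when $L$ is large. For large $L$ the function $b+4\theta^{-2}L^{-1}\Psi$ is therefore $\frac32$-Lipschitz, lies within $\eta/2$ of $d_{p}$, and has Hessian at least $2L^{-1}g$.

By the smoothing theorem of Greene and Wu \cite[Section 2]{GW1979}, such a function is, on compact subsets, a uniform limit of smooth functions with arbitrarily small loss in the Lipschitz constant and in the lower Hessian bound. This gives $\Phi$.
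\end{proof}

We call $r$ an \emph{$\eta$-good radius} at $p$ if (\ref{good}) holds. Since $\alpha_{p}$ is monotone and bounded, for every $\bar{r}\le r_{0}/2L$ one of the radii
\begin{equation}\label{pigeon}
\bar{r}\,(\eta/10L)^{j},\qquad0\le j\le|\mathbb{S}^{n-1}|/\zeta,
\end{equation}
is $\eta$-good.

\subsection{The Monge--Amp\`ere equation}

We use the following case of a theorem of Guan \cite[Section 5]{Gu1998}.

\begin{thm}\label{Guan}
Let $\Omega$ be a domain in a Riemannian manifold, and let $\psi$ be a smooth positive function on $TM|_{\Omega}$. Suppose that $\underline{w}\in C^{\infty}(\Omega)$ vanishes on $\partial\Omega$ and satisfies $\nabla^{2}\underline{w}>0$ and $\det\nabla^{2}\underline{w}\ge\psi(x,\nabla\underline{w})$. Then there is $w\in C^{\infty}(\Omega)$, vanishing on $\partial\Omega$, with $\nabla^{2}w>0$ and $\det\nabla^{2}w=\psi(x,\nabla w)$.
\end{thm}

Let $(M,g,p)\in\mathcal{M}(n,v)$ satisfy the hypotheses of Theorem \ref{thm1}. Then $Rm+2G$ satisfies (P) and has positive sectional curvature. We choose constants depending only on $n$ and $v$, in the following order.
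\begin{itemize}
\item Let $c_{1}=c\nu_{0}$ be the constant in (\ref{ABP}) below. Fix an integer $J>16\Lambda^{2}C_{0}/c_{1}$, and put $a=2^{-J-7}$.
\item Let $L$ and $\zeta$ be given by Lemma \ref{round} for $\eta=a$, and put $\mu=a/L$.
\item Fix $t\ge2/\mu$ with $2C_{0}/(t\mu)\le2^{-J-1}c_{1}$.
\item Fix $\bar{r}>0$ with $2\bar{r}^{2}\le c_{0}\mu^{2}$ and $(2L+t+2)\bar{r}\le r_{0}$.
\end{itemize}
By (\ref{pigeon}) there is an $a$-good radius $r\in[r_{*},\bar{r}]$, where $r_{*}=r_{*}(n,v)>0$. We work at scale $r$. The tensor $Rm+2G$ of the original metric becomes $W=Rm+2r^{2}G$, and the measure $\D(W)^{n/2}d\mu_{g}$ is unchanged by the scaling.

Let $\Phi$ be given by Lemma \ref{round}, and let $\Omega=\{\Phi\le1\}$. Then
\[
B_{1-a}(p)\subset\Omega\subset\overline{B}_{1+a}(p).
\]
Since $\Phi$ is convex along minimizing geodesics from $p$, the set $\Omega$ is star-shaped about $p$ and $\nabla\Phi\ne0$ on $\partial\Omega$. So $\Omega$ is a domain.

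By Lemma \ref{algebra}(ii) there is a smooth $f$ with $0<\D(W)\le f\le2\D(W)$. Let
\[
\beta(s)=\tfrac12\left(s+\sqrt{s^{2}+a^{2}}\right),\qquad\text{so that}\quad\beta>0,\quad s_{+}\le\beta(s)\le s_{+}+a.
\]
Consider the problem
\begin{equation}\label{MA}
\det\nabla^{2}w=\left(\Lambda^{2}f\,\beta\!\left(1-|\nabla w+a\nabla\Phi|^{2}\right)\right)^{n/2}\ \text{ in }\Omega,\qquad w=0\ \text{ on }\partial\Omega.
\end{equation}
The right side is smooth, positive and bounded, so a large multiple of $\Phi-1$ is a subsolution. Theorem \ref{Guan} gives a smooth solution with $\nabla^{2}w>0$. Put
\[
u=w+a(\Phi-1),\qquad\tau=1-|\nabla u|^{2}.
\]
Then $\nabla^{2}u\ge\nabla^{2}w+\mu g$, and $u$ satisfies (\ref{subsol}) with $\kappa=2r^{2}$. By Proposition \ref{absorb},
\begin{equation}\label{budget}
\int_{\{\tau>0\}}\left(\det\nabla^{2}u+N_{1}(W,\nabla^{2}u)\right)d\mu_{g}\le C_{0}.
\end{equation}
Because (\ref{MA}) is an equality, Lemma \ref{algebra}(i) also gives
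\begin{equation}\label{tight}
N_{1}(W,\nabla^{2}u)\ge\D(W)(\det\nabla^{2}w)^{1-2/n}\ge\frac{\det\nabla^{2}w}{2\Lambda^{2}\beta(\tau)}.
\end{equation}

\subsection{The gradient estimate}

The next lemma is the key step. It plays the bound (\ref{budget}) against the factor $1/\beta(\tau)$ in (\ref{tight}).

\begin{lem}\label{depth}
We have $-w(p)\le1-32a$.
\end{lem}

\begin{proof}
Suppose that $-w(p)>1-32a$. For $1\le j\le J$ let
\begin{align*}
Y_{j} & =\left\{ y\in M;\ 1-\tfrac78\,2^{-j}\le d(p,y)/t\le1-\tfrac58\,2^{-j}\right\} ,\\
E_{j} & =\left\{ x\in\Omega;\ 1-2^{-j}<|\nabla u(x)|<1-2^{-j-1}\right\} .
\end{align*}
The sets $E_{j}$ are disjoint and contained in $\{\tau>0\}$. By (\ref{volume}), $V_{g}(Y_{j})\ge c\nu_{0}2^{-j}t^{n}$.

Fix $y\in Y_{j}$ and write $\rho=d(p,y)$, so that $\rho/t\le1-80a$. Consider $w+d_{y}^{2}/2t$ on $\Omega$. On $\partial\Omega$ it is at least
\[
\frac{(\rho-1-a)^{2}}{2t}\ge\frac{\rho^{2}}{2t}-(1+a)(1-80a)>\frac{\rho^{2}}{2t}+w(p).
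\]
So it attains its minimum at an interior point $x$. There $d_{y}^{2}$ is touched from below by a smooth function. Hence $x$ is not in the cut locus of $y$ \cite[Proposition 2.5]{CMS2001}, and
\[
y=\exp_{x}(t\nabla w),\qquad|\nabla w(x)|=d(x,y)/t,\qquad t\nabla^{2}w+\tfrac12\nabla^{2}d_{y}^{2}\ge0.
\]
It follows that $\left||\nabla u(x)|-\rho/t\right|\le2/t+2a\le3a<2^{-j}/8$. Thus $x\in E_{j}$.

At such a point, the differential of the map $\exp(t\nabla w)$ is the composition of $t\nabla^{2}w+\frac12\nabla^{2}d_{y}^{2}$ with $d\exp_{x}$; see \cite{Ca1997,CMS2001}. The sectional curvature is at least $-r^{2}$, and $r\,d(x,y)\le1$. So comparison gives $|\det d\exp_{x}|\le C$ and $\frac12\nabla^{2}d_{y}^{2}\le2g$. The Jacobian is therefore at most $Ct^{n}\det(\nabla^{2}w+\frac2tg)$. By the area formula,
\begin{equation}\label{ABP}
\int_{E_{j}}\det\left(\nabla^{2}w+\tfrac2tg\right)d\mu_{g}\ge c_{1}2^{-j},\qquad c_{1}=c(n)\nu_{0}.
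\end{equation}

The polynomial $s\mapsto\det(\nabla^{2}w+sg)$ has nonnegative coefficients, and $2/t\le\mu$. Hence
\[
\det\left(\nabla^{2}w+\tfrac2tg\right)\le\det\nabla^{2}w+\frac{2}{t\mu}\det\nabla^{2}u.
\]
By (\ref{budget}) and the choice of $t$, we obtain $\int_{E_{j}}\det\nabla^{2}w\,d\mu_{g}\ge c_{1}2^{-j-1}$. On $E_{j}$ we have $\tau\le2^{1-j}$, so $\beta(\tau)\le2^{2-j}$. Now (\ref{budget}) and (\ref{tight}) give
\[
C_{0}\ge\sum_{j=1}^{J}\frac{c_{1}2^{-j-1}}{2\Lambda^{2}\,2^{2-j}}=\frac{c_{1}J}{16\Lambda^{2}},
\]
contrary to the choice of $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $x\in B_{a}(p)$. Extend a minimizing geodesic from $x$ to $p$ beyond $p$ by the length $1-a$. It stays in $\Omega$, where $w$ is convex and nonpositive. Hence $-w(x)\le-w(p)/(1-a)$. The unit speed geodesic from $x$ in the direction of $\nabla w(x)$ stays in $\Omega$ for time $1-2a$. So by convexity and Lemma \ref{depth},
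\[
|\nabla w(x)|\le\frac{-w(x)}{1-2a}\le\frac{1-32a}{(1-a)(1-2a)}\le1-28a.
\]
Thus $|\nabla u|\le1-26a$ and $\tau\ge a$ on $B_{a}(p)$. By (\ref{N1lower}) and (\ref{budget}),
\[
\int_{B_{a}(p)}\D(W)^{n/2}\,d\mu_{g}\le C_{0}\,a^{1-n/2}.
\]
In the original metric, this bounds the integral of $\D(Rm+2G)^{n/2}$ over $B_{ar_{*}}(p)$.

For every $p'\in B_{1}(p)$ we have $(M,g,p')\in\mathcal{M}(n,v')$ with $v'=c(n)v$. So the same estimate holds on a ball of definite radius about $p'$. A number of these balls depending only on $n$ and $v$ covers $B_{1}(p)$. Since $\D(Rm+G)\le\D(Rm+2G)$, the theorem follows.
\end{proof}

\section{Proof of Theorems \ref{thm2}, \ref{thm3} and \ref{thm4}}

The polynomial $H_{3}$ is not monotone in the curvature tensor. To use the Gauss equation in an induction, we therefore estimate all tensors between $0$ and $Rm+G$ at once.

\begin{prop}\label{sandwich}
Let $1\le k\le3$, $n\ge2k$ and $(M,g,p)\in\mathcal{M}(n,v)$. Let $S$ be a continuous field of algebraic curvature tensors with $0\le S\le Rm+G$. Then
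\[
\int_{B_{1}(p)}|H_{k}(S)|\,d\mu_{g}\le C(n,v).
\]
\end{prop}

For $k=1$ this follows from (\ref{Petrunin}). For $k\in\{2,3\}$ and $n=2k$ it follows from Theorem \ref{thm1}, because Lemma \ref{algebra} gives
\[
|H_{k}(S)|\le C\D(S)^{k}\le C\D(Rm+G)^{k}.
\]
So we fix $k\in\{2,3\}$ and $n>2k$, and assume the proposition in dimension $n-1$. We also fix $\delta=\frac{1}{50}$ and $\eta=\delta/20$.

\subsection{Estimates on annuli}

\begin{lem}\label{levels}
Let $r$ be an $\eta$-good radius at $p$. At scale $r$, let $F$ be smooth on $B_{2}(p)$ with $\nabla^{2}F>0$ and $|F-d_{p}|\le5\eta$. For $s\in[0.4,1.1]$, the set $\Sigma=\{F=s\}$ is a closed connected hypersurface. Its intrinsic diameter is at most $C(n)$, and its volume is at least $c(n)\nu_{0}$.
\end{lem}

\begin{proof}
The set $\{F\le s\}$ is compact and star-shaped about $p$. Convexity along minimizing geodesics from $p$ gives
\[
|\nabla F|\ge\frac{F-5\eta}{F+5\eta}\ge0.9\quad\text{on }\{F\ge s\}.
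\]
As in Lemma \ref{Thom}, $\{F\le s\}$ is a ball. So $\Sigma$ is a sphere.

Each minimizing geodesic of length $2$ from $p$ crosses $\Sigma$ once, transversally, at a distance at least $1/3$ from $p$. The area element of $\Sigma$ at the crossing is at least the polar volume density. By comparison along these geodesics, $V_{g}(B_{3}(p)\setminus B_{2}(p))\le C(n)|\Sigma|$. Now (\ref{volume}) gives the volume bound.

Let $x,y\in\Sigma$ with $d(x,y)\le\delta$. Follow the outward normal geodesics from $x$ and $y$ for time $2\delta$, to points $x'$ and $y'$. These segments lie in $\{F\ge s\}$, and
\[
d_{p}(x'),\,d_{p}(y')\ge s+1.8\delta-5\eta\ge s+1.5\delta,\qquad d(x',y')\le5\delta.
\]
Since $\nabla^{2}d_{p}^{2}\le4g$ in the barrier sense, along a minimizing geodesic from $x'$ to $y'$ we have
\[
d_{p}^{2}\ge(s+1.5\delta)^{2}-\tfrac12(5\delta)^{2}\ge(s+\delta)^{2}.
\]
So $F>s$ on this geodesic. We have joined $x$ to $y$ in $\{s\le F\le1.4\}$ by a curve of length at most $9\delta$.

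The flow of $-\nabla F/|\nabla F|^{2}$ maps level sets to level sets, and it contracts their metrics because $\nabla^{2}F>0$. Projection onto $\Sigma$ along this flow therefore does not increase length. Hence $x$ and $y$ have distance at most $9\delta$ in $\Sigma$. Finally, $\Sigma$ is connected and is covered by $C(n)$ balls of $M$ of radius $\delta/2$. This gives the diameter bound.
\end{proof}

\begin{lem}\label{annulus}
Under the hypotheses of Proposition \ref{sandwich}, if $r$ is an $\eta$-good radius at $p$, then
\[
r^{2k-n}\int_{B_{r}(p)\setminus B_{r/2}(p)}|H_{k}(S)|\,d\mu_{g}\le C(n,v).
\]
\end{lem}

\begin{proof}
Work at scale $r$, where the rescaled tensor $S$ still satisfies $0\le S\le Rm+G$. Put $T=B_{1}(p)\setminus B_{1/2}(p)$. Define a quadratic form $E$ by
\[
E(\xi,\xi)=*\frac{S^{k}g^{n-2k-1}(\xi\otimes\xi)}{k!\,(n-2k-1)!}.
\]
Then $E(\xi,\xi)=H_{k}(S|_{\xi^{\perp}})$ for unit $\xi$, and $\operatorname{tr}E=(n-2k)H_{k}(S)$.

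Let $F$ and $\Sigma$ be as in Lemma \ref{levels}, and suppose that $|\nabla F|\le4$. The second fundamental form of $\Sigma$ is positive, so the Gauss equation gives
\[
0\le S|_{T\Sigma}\le Rm_{\Sigma}+G.
\]
By Lemma \ref{levels} and the Bishop--Gromov comparison, $\Sigma$ is covered by $C(n)$ of its unit balls, each of volume at least $c(n,v)$. The induction hypothesis gives $\int_{\Sigma}|H_{k}(S|_{T\Sigma})|\le C(n,v)$. By the coarea formula,
\begin{equation}\label{coarea}
\int_{T}|E(\nabla F,\nabla F)|\,d\mu_{g}\le C(n,v).
\end{equation}

Take $\Phi$ from Lemma \ref{round} and the points $q_{i}$ from Lemma \ref{directions}, with the same $L$. Let
\[
F_{i}=\Phi+\eta\left(d(p,q_{i})-d_{q_{i}}\right).
\]
On $B_{3}(p)$ this function is $3$-Lipschitz and lies within $4\eta$ of $d_{p}$. By (\ref{hess}), its Hessian is at least $(1-2\eta)L^{-1}g$. By \cite{GW1979} it is a uniform limit on $B_{2}(p)$ of smooth strictly convex functions to which (\ref{coarea}) applies. By convexity, their gradients converge at every point where $F_{i}$ is differentiable. So by Fatou's lemma, (\ref{coarea}) holds for $F_{i}$. Almost everywhere $\nabla F_{i}=\nabla\Phi+\eta\xi_{i}$, where $\xi_{i}$ is the direction to $q_{i}$.

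At a fixed point, put $z=\nabla\Phi$ and $Q(\xi)=E(z+\eta\xi,z+\eta\xi)$. If $Q$ vanishes on the unit sphere, its odd part gives $E(z,\cdot)=0$, and then its even part gives $E=0$. Since $|z|\le2$, compactness yields $\max_{|\xi|=1}|Q|\ge c(n)|E|$. By Lemma \ref{directions},
\[
|H_{k}(S)|\le C(n)|E|\le C(n)\theta^{-1}\sum_{i=1}^{N}|E(\nabla F_{i},\nabla F_{i})|
\]
almost everywhere on $T$. Integration finishes the proof.
\end{proof}

\subsection{From annuli to balls}

\begin{proof}[Proof of Proposition \ref{sandwich}]
Suppose that the integrals tend to infinity along a sequence $(M_{j},g_{j},p_{j},S_{j})$. Let
\[
\Theta_{j}=\sup\left\{ s^{2k-n}\int_{B_{s}(x)}|H_{k}(S_{j})|\,d\mu_{g_{j}};\ 0<s\le1,\ d(p_{j},x)+2s\le4\right\} .
\]
Each $\Theta_{j}$ is finite, and $\Theta_{j}\to\infty$. Choose a ball which realizes at least half of the supremum, with center $x_{j}$, and rescale it to radius one. The rescaled tensors still satisfy $0\le S_{j}\le Rm+G$. The rescaled manifolds, pointed at any point of $B_{2}(x_{j})$, belong to $\mathcal{M}(n,v')$ for some $v'=v'(n,v)>0$. The measures $m_{j}=\Theta_{j}^{-1}|H_{k}(S_{j})|\,d\mu_{g_{j}}$ satisfy
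\[
m_{j}(B_{1}(x_{j}))\ge\tfrac12,\qquad m_{j}(B_{s}(y))\le s^{n-2k}\quad\text{for }y\in\overline{B}_{3/2}(x_{j}),\ s\le\tfrac14.
\]
Along a subsequence, the manifolds converge in the pointed Gromov--Hausdorff sense to a space $(X,x)$, and the restrictions of $m_{j}$ to $\overline{B}_{3/2}(x_{j})$ converge weakly to a measure $m$. Then $m(\overline{B}_{1}(x))\ge\frac12$. Since $n>2k$, the measure $m$ has no atoms.

Let $y\in\overline{B}_{1}(x)$ and $y_{j}\to y$. By Helly's theorem, along a further subsequence the functions $\alpha_{y_{j}}$ converge pointwise to a bounded monotone function. This function has a limit at $0$. Hence there is $r_{y}\in(0,\frac14)$ such that each $r<r_{y}$ is an $\eta$-good radius at $y_{j}$ for all large $j$ in that subsequence. By Lemma \ref{annulus} and $\Theta_{j}\to\infty$,
\[
m(\{r/2<d_{y}<r\})=0\quad\text{for all }r<r_{y}.
\]
As $m(\{y\})=0$, it follows that $m(B_{r_{y}}(y))=0$. Finitely many such balls cover $\overline{B}_{1}(x)$, which is a contradiction.
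\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem \ref{thm2}]
By (\ref{binomial}), $H_{k}(Rm)$ is a linear combination of the $H_{j}(Rm+G)$, $0\le j\le k$, with coefficients depending only on $n$. Proposition \ref{sandwich} and the Bishop inequality give the first estimate. For $n\le6$ the second estimate follows from Theorem \ref{thm1} and Lemma \ref{algebra}(ii). For $n>6$, apply Proposition \ref{sandwich} with $k=3$ to $S=(1+K_{\min})G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For all $p$ and $l$ we have $(M,l^{-2}g,p)\in\mathcal{M}(n,\nu\omega_{n})$. Apply Proposition \ref{sandwich} in this metric to $S=Rm$ and to $S=K_{\min}G$, and scale back.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
The integral of $\D(Rm)^{n/2}$ is scale invariant. Apply Theorem \ref{thm1} to $l^{-2}g$, use $\D(Rm)\le\D(Rm+G)$, and let $l\to\infty$. Together with Lemma \ref{algebra}, this gives all the assertions except the last inequality.

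Let $n=6$. Lemma \ref{round} and (\ref{pigeon}), applied to $l^{-2}g$ with $l\to\infty$, show that $M$ is exhausted by domains $\Omega=\{\Phi\le1\}$ with $\nabla^{2}\Phi>0$. These domains are balls, so $\chi(M)=1$. Fix one of them. For small $\varepsilon>0$, choose a smooth convex increasing function $F$ with $F'=\varepsilon$ on $(-\infty,1-\varepsilon]$, such that $u=F(\Phi)$ has $|\nabla u|\ge1$ on $\partial\Omega$.

Apply Lemma \ref{Thom} with a nonzero family of weights (\ref{weights}), regarded as functions of $|\nabla u|^{2}$. By (P), the terms $N_{0}$, $N_{1}$ and $N_{2}$ are nonnegative. Hence
\[
\int_{\Omega}\phi_{3}(|\nabla u|^{2})H_{3}\,d\mu_{g}\le\int_{\mathbb{R}^{6}}\phi_{0}(|y|^{2})\,dy=\frac{\pi^{3}}{2}\int_{0}^{1}s^{2}\phi_{0}(s)\,ds=(2\pi)^{3}\phi_{3}(0),
\]
where the last step is three integrations by parts. As $\varepsilon\to0$, we have $|\nabla u|\to0$ in the interior of $\Omega$. So $\int_{\Omega}H_{3}\,d\mu_{g}\le(2\pi)^{3}$. Since $H_{3}\in L^{1}(M)$, we may let $\Omega$ exhaust $M$.
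\end{proof}

\end{document}
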